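\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[margin=2.2cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newenvironment{proof}{\noindent\emph{\textbf{Proof}}\\$\lhd$~}{~$\rhd$\medskip}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\I}{\mathcal I}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\ep}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\sd}{\mathbin{\triangle}}

\begin{document}

\title{Gaussian fluctuations of the shortest cycle cover via the heat flow}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Covering a set of points by disjoint cycles of minimal total length is the classical relaxation of the travelling salesman problem. For $n$ uniform points in the unit cube this length obeys a law of large numbers, but no limit law was known for its fluctuations. We prove that, in every dimension $d\geq 3$, its variance is equivalent to a positive multiple of $n^{1-2/d}$ and its fluctuations are Gaussian. The proof lets the points follow the heat flow for a short time and compares the dual solutions before and after. This shows that two optimizers in infinite volume differ along at most one line, which is too little to affect the variance.
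\end{abstract}

\section{Introduction}

The length of the best network of a given type through random points is a basic object of probabilistic combinatorial optimization. Since the theorem of J.~Beardwood, J.~H.~Halton and J.~M.~Hammersley \cite{BHH} on the travelling salesman tour, its first order behaviour has been obtained by subadditivity for a large class of problems, see the monographs \cite{Steele,Yukich}. Much less is known at the next order. When the optimal network is not produced by a local or greedy rule, proving a central limit theorem for its length is a long-standing problem, discussed in these monographs and in \cite{ChaICM}.

Here we solve this problem for the travelling salesman problem without its connectivity constraint. A \emph{$2$-factor}, or cycle cover, of a finite family $Y$ of points of $\R^d$ is a simple graph on $Y$ in which every vertex has degree two. Writing $\ell$ for the total Euclidean length, we let
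$$
F(Y)=\min\{\ell(x)\,;\ x \text{ is a $2$-factor of } Y\},
$$
and $F(Y)=0$ if $Y$ has at most two points. Let $F_n$ be the value of $F$ on $n$ independent uniform points of $[0,1]^d$. Then $n^{1/d-1}F_n$ converges to a positive constant, which A.~Frieze and W.~Pegden \cite{FP} proved to be strictly smaller than the travelling salesman constant. The Efron--Stein inequality gives $\Var F_n\leq Cn^{1-2/d}$.

\medskip

Central limit theorems for random optimization problems have been obtained mainly in two situations.

\medskip

$\bullet$ The first one is that of geometric graphs built by a local or greedy rule. Nearest neighbour graphs were treated by F.~Avram and D.~Bertsimas \cite{AB}, and the minimal spanning tree by K.~S.~Alexander \cite{Alex} and by H.~Kesten and S.~Lee \cite{KL}. Rates are given in \cite{CS}, and a general theory in \cite{PY}. In these works the rule is used to show that the effect of one point stabilizes.

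\medskip

$\bullet$ The second one is that of independent edge weights. S.~Cao \cite{Cao} treated sparse random graphs, K.~Krishnan and G.~Ray \cite{KR} the monomer-dimer model on $\Z^d$, and G.~Mordant \cite{Mor} the assignment problem on the complete bipartite graph.

\medskip

Neither approach applies to $F$. The edge lengths are dependent, and moving one point may reroute the optimum along an alternating path of any length. It is not even clear that the optimal edges near a given point settle down when the cube grows.

\medskip

Our main result, Theorem~\ref{thm-main}, is that for every $d\geq3$ there exists $\tau\in(0,\infty)$ such that
\begin{equation}\label{eq-main}
n^{2/d-1}\Var F_n\longrightarrow\tau^2
\qquad\text{and}\qquad
\frac{F_n-\E F_n}{\sqrt{\Var F_n}}\Longrightarrow\mathcal N(0,1).
\end{equation}
To our knowledge neither limit was known in any dimension $d\geq2$.

The proof rests on a result in infinite volume. We call \emph{ground states} a class of optimal stationary $2$-factors of a Poisson process, which contains all local limits of finite optimizers. Theorem~\ref{thm-line} states that \emph{two ground states differ along at most one bi-infinite alternating trail}. This is reminiscent of the single domain wall theorem of C.~M.~Newman and D.~L.~Stein \cite{NS} for planar spin glasses, and comparing limits of finite optimizers to bound fluctuations goes back to M.~Aizenman and J.~Wehr \cite{AW}. Stationary minimal matchings of Poisson points are studied in \cite{HJW}.

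Our argument uses the heat flow instead of planarity. Moving each point by a Gaussian vector of size $\ep$ preserves the Poisson law, so a ground state stays optimal up to $O(\ep^2)$ per point. Along a trail of disagreement, the dual variables must then follow a random walk with steps of size $\ep$. But they can be chosen as measurable functions of the points, so they hardly move. With two trails these requirements are incompatible. With one trail, one can pass from one optimizer to the other in a cube of side $L$ at cost $O(L)$. This is negligible compared with the fluctuations $L^{d/2}$ when $d\geq3$.

\medskip

Section~\ref{sec-heat} collects elementary bounds and describes the heat flow. Ground states and their dual variables are constructed in section~\ref{sec-ground}, and section~\ref{sec-line} is devoted to the theorem on a single trail. In section~\ref{sec-blocks} we deduce that $F$ is close in variance to a sum of independent terms, and \eqref{eq-main} is proved in section~\ref{sec-clt}.

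We do not treat the case $d=2$, and we obtain no rate of convergence. The travelling salesman tour itself is beyond the method, which uses Edmonds' description of the convex hull of the $2$-factors.

\section{The cost along the heat flow}
\label{sec-heat}

From now on $d\geq3$. A configuration is a family of points $X_v$ indexed by vertices $v$, with repetitions allowed, and $Y+k\delta_p$ is $Y$ with $k$ extra copies of $p$. For a pair $e=vw$ of vertices and a graph $x$ we let
$$
\ell_e=|X_v-X_w|,\qquad n_{vw}=\frac{X_v-X_w}{|X_v-X_w|},\qquad u_v(x)=\sum_{w\,:\,vw\in x}n_{vw}.
$$
Graphs are identified with their edge sets, and are called \emph{even} if all their degrees are even. For $Y$ and $p$ in a cube $\Lambda$, let $\rho(p,Y)$ be the distance from $p$ to the third nearest point of $Y$, or the diameter of $\Lambda$ if $|Y|\leq2$.

\begin{lem}\label{lem-elem}
Let $Y$ be a finite configuration in a cube $\Lambda$, and $p\in\Lambda$.
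\begin{enumerate}[(i)]
\item If $H$ is an even multigraph on $Y$ whose components all have at least three vertices, then $F(Y)\leq\ell(H)$.
\item $F$ is $2$-Lipschitz in each point. Almost everywhere $\nabla_vF=u_v(x)$, where $x$ is an optimal $2$-factor.
\item $F(Y+k\delta_p)$ does not depend on $k\geq3$.
\item $|F(Y+\delta_p)-F(Y)|\leq3\rho(p,Y)$. If $|Y|\geq3$, then $F(Y+\delta_p)\leq F(Y)+2\operatorname{dist}(p,Y)$.
\item If $\Lambda$ has integer side $m$, then $F(Y)\leq C(d)\,(|Y|+m^d)$.
\end{enumerate}
\end{lem}

\begin{proof}
For (i), follow an Euler tour of each component and skip the repeated vertices. Point (ii) holds because $F$ is the minimum of the functions $\ell(x)$. For (iii), identify the copies of $p$ in an optimal $2$-factor, attach any number $k-1\geq2$ of copies to this vertex by double edges of length zero, and use (i).

In (iv) the case $|Y|\leq2$ is clear. Otherwise the upper bound follows by attaching $p$ to its nearest point by a double edge. For the lower bound, take an optimal $2$-factor of $Y+\delta_p$ and skip $p$. If $p$ lies on a triangle, first attach it by a double edge to one of its three nearest points outside this triangle, and then skip $p$ in an Euler tour. For (v), visit the unit cubes of $\Lambda$ one after the other, consecutive cubes being adjacent.
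\end{proof}

Let $X$ be a Poisson process on $\R^d$ with intensity $\lambda\geq1$, labelled as follows. The \emph{cells} $k+[0,1]^d$, $k\in\Z^d$, contain independent Poisson numbers $N_k$ of points. The vertex set is $V=\{(k,i);\,1\leq i\leq N_k\}$, and $X_v=k+U_v$ for $v=(k,i)$, where the $U_v$ are independent and uniform on $[0,1]^d$. Unless otherwise stated, constants depend only on $d$ and on an upper bound for $\lambda$.

Let $\Pi:\R^d\to[0,1]^d$ replace each coordinate by its distance to $2\Z$. For a family $h=(h_v)$ of vectors we let
$$
X^h_v=k+\Pi(U_v+h_v),\qquad v=(k,i).
$$
Let $\xi=(\xi_v)$ be standard Gaussian vectors, independent of each other and of everything else. Then $X^{\ep\xi}$ is obtained by running a reflected Brownian motion from each point, inside its cell, during the time $\ep^2$. It has the same vertex set and the same law as $X$.

Let $a_v$ be the distance from $X_v$ to the nearest other point, $b_v$ its distance to the boundary of its cell, and
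$$
\omega_v(t)=\frac{t^2}{a_v}+2t\,\one_{\{b_v\leq t\}}.
$$

\begin{lem}\label{lem-taylor}
For all $h$ and all pairs $vw$,
$$
\big|\ell_{vw}(X^h)-\ell_{vw}(X)-\langle h_v-h_w,n_{vw}\rangle\big|\leq\omega_v(|h_v|)+\omega_w(|h_w|).
$$
Moreover the sum of $\omega_v(t)$ over the points of a cell has expectation at most $Ct^2$.
\end{lem}

\begin{proof}
For vectors $z\neq0$ and $k$ there holds $0\leq|z+k|-|z|-\langle k,z\rangle/|z|\leq|k|^2/(2|z|)$. We apply this with $z=X_v-X_w$ and $k=h_v-h_w$. Besides, $|X_v^h-X_v-h_v|$ is at most $2|h_v|$, and vanishes if $b_v>|h_v|$. The last assertion holds since $1/a_v$ is integrable in dimension $d\geq2$.
\end{proof}

\begin{lem}\label{lem-cont}
If $\Psi$ is an integrable function of $X$ with values in a separable Banach space, then $\E\|\Psi(X^{\ep\xi})-\Psi(X)\|\to0$ as $\ep\to0$.
\end{lem}

\begin{proof}
This is clear if $\Psi$ is bounded and continuous for the product topology. Such functions are dense in $L^1$, and $X^{\ep\xi}$ has the law of $X$.
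\end{proof}

\section{Ground states and their dual variables}
\label{sec-ground}

\subsection{Definition}

A random structure on $V$ is \emph{stationary} if its joint law with $X$ is invariant under $\Z^d$. It need not be a function of $X$. Consider stationary weights carried by finite objects, such as vertices, pairs or finite sets of vertices. We root each object at its lexicographically first vertex, and call \emph{intensity} $\I$ of the weights the expected total weight of the objects rooted in a given cell. We use the mass transport principle \cite[Chapter 8]{LyP}: the intensity of a sum over pairs of objects can be computed from either member of the pair.

Let $R_v$ be the distance from $X_v$ to its fourth nearest neighbour. It has moments of all orders.

\begin{defi}
A ground state is a stationary $2$-factor $x$ of $X$, with $\I(\ell\,\one_x)<\infty$, for which there exist jointly stationary numbers $|y_v|\leq R_v$ such that the weights $J_{vw}=\ell_{vw}-y_v-y_w$ satisfy
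\begin{equation}\label{eq-ground}
\sum_{e\in D\setminus x}J_e\geq\sum_{e\in D\cap x}J_e\qquad\text{for every finite even graph $D$.}
\end{equation}
\end{defi}

For a set $S$ of vertices, $\delta S$ is the set of pairs with exactly one end in $S$. A \emph{blossom} is a couple $\alpha=(S,T)$, where $S$ is finite and $T\subset\delta S$ is finite with odd cardinality. We let $\sigma_\alpha(e)$ be $1$ on $\delta S\setminus T$, $-1$ on $T$, and $0$ elsewhere. For a locally finite even graph $x$ the number
$$
s_\alpha(x)=|(x\cap\delta S)\sd T|-1=\sum_{e\in x}\sigma_\alpha(e)+|T|-1
$$
is an even nonnegative integer, because $|x\cap\delta S|$ is even.

We shall use two classical theorems on finite complete graphs, see \cite[Chapters 29 and 30]{Sch}.

\medskip

$\bullet$ (J.~Edmonds \cite{Edm}) The convex hull of the $2$-factors is the set of vectors $x$ with coordinates in $[0,1]$ such that $\sum_wx_{vw}=2$ for all $v$ and $\sum_e\sigma_\alpha(e)x_e+|T|-1\geq0$ for all blossoms $\alpha$.

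\medskip

$\bullet$ (J.~Edmonds and E.~L.~Johnson \cite{EJ}) Let $w_e\geq0$ be weights, and $O$ a set of vertices with even cardinality. The minimal weight of a graph whose vertices of odd degree are exactly those of $O$ is the maximum of $\sum_S\zeta_S$. Here $\zeta\geq0$ is carried by the sets $S$ with $|S\cap O|$ odd, and satisfies $\sum_{S:\,e\in\delta S}\zeta_S\leq w_e$ for all $e$.

\subsection{Examples: limits of finite optimizers}

\begin{lem}\label{lem-pot}
Let $x$ be an optimal $2$-factor of a finite configuration with at least five points. Then \eqref{eq-ground} holds for some $y$ with $|y_v|\leq R_v$, where $R_v$ is computed in this configuration.
\end{lem}

\begin{proof}
Let $y$ be Lagrange multipliers for the degree equations in Edmonds' linear program. Then $x$ minimizes $\sum J_ex_e$ under the remaining inequalities. Every even graph satisfies them, in particular $x\sd D$, and this gives \eqref{eq-ground}. It follows that $\ell(x')-\ell(x)\geq\pm2y_v$ for any simple graph $x'$ with degree $2\pm2$ at $v$ and degree $2$ elsewhere.

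Let $v_1,v_2$ be the neighbours of $v$ in $x$. At most one other vertex is adjacent to both. Hence one of the four nearest neighbours $a$ of $v$ lies on an edge $ab\in x$ which avoids $v,v_1,v_2$. Replacing $ab$ by $av$ and $vb$ costs at most $2\ell_{av}$, so $y_v\leq R_v$.

If $v_1v_2\notin x$, then skipping $v$ gives $y_v\geq0$. Otherwise we replace $vv_1,vv_2,ab$ by $av_1,v_2b$. This also costs at most $2\ell_{av}$, so $y_v\geq-R_v$.
\end{proof}

We now introduce the two functionals to be compared. Given integers $M\leq m$, we call \emph{blocks} the $\lfloor m/M\rfloor^d$ cubes of the grid $M\Z^d$ contained in $[0,m]^d$, and we let
\begin{equation}\label{eq-F12}
F^1=F(X\cap[0,m]^d),\qquad F^2=\sum_{B\text{ block}}F(X\cap B).
\end{equation}
Let $x^1$ be an optimal $2$-factor for $F^1$, and $x^2$ the union of optimal $2$-factors of the blocks. We consider any sequence of parameters such that
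\begin{equation}\label{eq-regime}
M\to\infty,\qquad m/M\to\infty,\qquad\lambda\to\lambda_0\in[1,\infty).
\end{equation}

\begin{lem}\label{lem-limit}
Under \eqref{eq-regime}, the triple $(X,x^1,x^2)$ seen from a uniformly chosen cell of $[0,m]^d$ is tight. In every limit, $X$ is a Poisson process with intensity $\lambda_0$, and $x^1,x^2$ are jointly stationary ground states of $X$.
\end{lem}

The topology is the product one, the numbers $N_k$ and the labels of the neighbours of each vertex being discrete variables.

\medskip

\begin{proof}
With probability tending to one, a given window around the chosen cell lies in one block, and the numbers $R_v$ in this window are the same for $X$, for the cube and for the block. By Lemma~\ref{lem-elem}~(v) we have $\E\ell(x^i)\leq Cm^d$, so the neighbours of each vertex are tight. So are the multipliers of Lemma~\ref{lem-pot}. Limits are stationary because the cell is uniform, have finite mean length by Fatou's lemma, and satisfy \eqref{eq-ground}, which is a closed condition for each $D$.
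\end{proof}

\subsection{A dual solution which depends only on the points}

\begin{prop}\label{prop-dual}
There exist a constant $\beta$ and measurable, translation equivariant functions $y_v\in\R$, $z_\alpha\geq0$ and $r_e^\pm\geq0$ of $X$ alone, with the following properties.
\begin{enumerate}[(i)]
\item For every pair $e=vw$,
$$
\ell_e=y_v+y_w+\sum_\alpha z_\alpha\sigma_\alpha(e)+r_e^+-r_e^-,\qquad|y_v|\leq R_v,\qquad\sum_{\alpha:\,e\in\delta S}z_\alpha\leq\ell_e+R_v+R_w.
$$
\item For every stationary $2$-factor $x$ with finite mean length,
\begin{equation}\label{eq-slack}
\I(\ell\,\one_x)-\beta=\I\big(z\,s(x)\big)+\I(r^+\one_x)+\I\big(r^-(1-\one_x)\big).
\end{equation}
\item Every ground state $x$ satisfies $\I(\ell\,\one_x)=\beta$.
\end{enumerate}
\end{prop}

The right-hand side of \eqref{eq-slack} is a sum of nonnegative terms. We call it the \emph{slack} of $x$.

\medskip

\begin{proof}
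Fix a ground state $x$, with its numbers $\tilde y_v$ and weights $J$. The graph $x^0=\{e;\,J_e<0\}$ is contained in $\{vw;\,\ell_{vw}<R_v+R_w\}$. So it is locally finite and $\I(|J|\one_{x^0})<\infty$. Let $j=x\sd x^0$. Condition \eqref{eq-ground} says that replacing $j$ by $j\sd D$ never decreases the total weight $|J|$.

\smallskip

\emph{Packing of cuts.} Let $\Lambda$ be a cube made of $n^d$ cells, chosen uniformly among those which contain the cell $0$. The part of $j$ inside $\Lambda$ has minimal weight $|J|$ among the graphs on $V\cap\Lambda$ with the same odd vertices. Take an optimal $\zeta$ in the Edmonds--Johnson theorem, by a translation equivariant rule. By complementary slackness, each $S$ with $\zeta_S>0$ is crossed by exactly one edge of this part of $j$, and $\sum_{S:\,e\in\delta S}\zeta_S=|J_e|$ for each such edge $e$. If $J_e\neq0$, we draw one of the sets $S$ crossed by $e$ with probability $\zeta_S/|J_e|$, and call it $S_e$.

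Let $n\to\infty$ along a subsequence, so that the sets $S_e$ converge in law jointly with $(X,x,\tilde y)$, in the compact product topology. Since the law of $(X,x,\tilde y)$ is fixed, the convergence can be tested against bounded measurable functions of this triple. We obtain stationary sets $S_e\subset V$, indexed by the edges $e\in j$ with $J_e\neq0$, such that $j\cap\delta S_e=\{e\}$ and, for every pair $f$,
\begin{equation}\label{eq-pack}
\E\Big[\sum_e|J_e|\,\one_{\{f\in\delta S_e\}}\,\Big|\,X,x,\tilde y\Big]\leq|J_f|.
\end{equation}

\emph{The cuts are finite.} Let $p(k)$ be the point of $X$ nearest to $k\in\Z^d$. Consider the family of pairs $\{p(k),p(k')\}$, for $k,k'$ neighbours in $\Z^d$, and $\{v,p(k)\}$, for $v$ in the cell $k$. The intensity of $|J|$ on this family is finite. By \eqref{eq-pack} and mass transport, each $S_e$ separates only finitely many of its members. Then $\{k;\,p(k)\in S_e\}$ has finite boundary in $\Z^d$, so it is finite or cofinite, and the same holds for $S_e$. Passing to the complement if necessary, we assume that $S_e$ is finite.

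Let $T_e=x^0\cap\delta S_e$. Its cardinality is odd, since $|x\cap\delta S_e|$ is even and $|j\cap\delta S_e|=1$. So $\alpha_e=(S_e,T_e)$ is a blossom, and $s_{\alpha_e}(x)=0$.

\smallskip

\emph{The dual variables.} We let
$$
\tilde z_\alpha=\E\Big[\sum_e|J_e|\,\one_{\{\alpha_e=\alpha\}}\,\Big|\,X,x,\tilde y\Big],\qquad\tilde r_f=J_f-\sum_\alpha\tilde z_\alpha\sigma_\alpha(f).
$$
If $\tilde z_\alpha>0$ and $f\in\delta S$, then $\sigma_\alpha(f)=-1$ exactly when $J_f<0$. By \eqref{eq-pack}, $\tilde r_f$ therefore lies between $0$ and $J_f$, and it vanishes on $j$. Hence its positive part $\tilde r^+$ vanishes on $x$, and its negative part $\tilde r^-$ vanishes outside $x$. Moreover $\I(\tilde z\,|T|)$ and $\I(\tilde r^-)$ are at most $\I(|J|\one_{x^0})$.

Thus $(\tilde y,\tilde z,\tilde r^\pm)$ satisfies (i). Summing (i) over the edges of a stationary $2$-factor and using mass transport gives \eqref{eq-slack}, with
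$$
\beta=2\,\I(\tilde y)+\I\big(\tilde z\,(1-|T|)\big)-\I(\tilde r^-).
$$
The slack of $x$ is zero, so $\beta=\I(\ell\,\one_x)$.

Finally let $y,z,r^\pm$ be the conditional expectations of $\tilde y,\tilde z,\tilde r^\pm$ given $X$. Property (i) and the value of $\beta$ are preserved, so (ii) holds. It shows that $\beta$ is the least mean length of a stationary $2$-factor. As the ground state $x$ was arbitrary, (iii) follows.
\end{proof}

\section{Two ground states differ along at most one line}
\label{sec-line}

A \emph{trail} is a walk which uses no edge twice. Given two $2$-factors $x^1$ and $x^2$, it is \emph{alternating} if its edges lie alternately in $x^1\setminus x^2$ and in $x^2\setminus x^1$.

\begin{thm}\label{thm-line}
Let $x^1$ and $x^2$ be jointly stationary ground states of $X$. Then, almost surely, $x^1\sd x^2$ is either empty or the edge set of one bi-infinite alternating trail.
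\end{thm}

\begin{proof}
\emph{Lines.} Each vertex has as many edges in $x^1\setminus x^2$ as in $x^2\setminus x^1$. We pair them, at random if there are two of each, and call each pair a \emph{passage}. This decomposes $x^1\sd x^2$ into alternating trails.

On a closed one, \eqref{eq-ground} applied to $x^1$ and to $x^2$ shows that the two kinds of edges have the same total length. This has probability zero. Indeed a signed sum of lengths of distinct pairs is analytic on the connected set of configurations of distinct points, and is not identically zero since it is not differentiable where the ends of one pair collide. So all the trails are bi-infinite, and we call them \emph{lines}.

To a passage $\pi$ at $v$, with edges $vw_1\in x^1$ and $vw_2\in x^2$, we attach the vector $A_\pi=n_{vw_2}-n_{vw_1}$. Almost surely these vectors are nonzero, and those of two passages at the same vertex are linearly independent. So there is a unit vector $A_\pi^*$, chosen by a fixed rule, which satisfies $\langle A_\pi,A_\pi^*\rangle>0$ and is orthogonal to the vector of the other passage at $v$, if there is one.

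\smallskip

\emph{Contacts.} Assume by contradiction that there are two lines with positive probability. Then there exist an integer $K$ and $c>0$ such that, with probability $c_0>0$, the cube $[0,K)^d$ contains a \emph{contact}. By this we mean two passages, at distinct vertices and on distinct lines, both with $\langle A_\pi,A_\pi^*\rangle\geq c$. We keep one contact in each cube of the grid $K\Z^d$ which has one, by an equivariant rule, and forget the others. In the rest of the proof constants may depend on $K$, $c$ and $c_0$.

By mass transport, a line which carries a passage of a contact carries infinitely many in both directions. We mark each contact independently with probability $q\leq1/20$, and cut the lines at the passages of marked contacts. This produces finite \emph{segments}. Let $n_\Sigma$ be the number of passages of contacts in the interior of a segment $\Sigma$. We call $\Sigma$ \emph{long} if $n_\Sigma\geq\lfloor1/(10q)\rfloor$. Four segments end at each marked contact. Since a contact has at most one passage on a given line, each of them is long with probability at least $(1-q)^{\lfloor1/(10q)\rfloor}\geq9/10$.

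Take a box made of $n^d$ cubes of the grid. Let $\mathcal G$ be the multigraph whose vertices are the marked contacts in this box, and whose edges are the long segments joining them. It has on average $c_0qn^d$ vertices and, by stationarity, at least $(9/5-o(1))c_0qn^d$ edges as $n\to\infty$. We choose a spanning tree in each component and call the remaining edges \emph{free}. For large $n$ there are on average at least $c_0qn^d/2$ free edges.

\smallskip

\emph{An even subgraph correlated with the noise.} For a segment $\Sigma$ we let
$$
g_\Sigma=\sum_\pi\langle\xi_{v(\pi)},A_\pi\rangle,\qquad\gamma_\Sigma={\sum_\pi}'\langle\xi_{v(\pi)},A_\pi^*\rangle.
$$
Here $v(\pi)$ is the vertex of $\pi$. The first sum runs over all interior passages of $\Sigma$, and the second one over those which belong to contacts. Given everything but $\xi$, these variables are jointly Gaussian and centred. A vertex carries at most one passage of a contact, so
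$$
\Var\gamma_\Sigma=n_\Sigma,\qquad\Cov(g_\Sigma,\gamma_\Sigma)\geq c\,n_\Sigma,\qquad\Cov(g_{\Sigma'},\gamma_\Sigma)=0\quad\text{if }\Sigma'\neq\Sigma.
$$
Let $\mathcal D$ be the unique even subgraph of $\mathcal G$ whose free edges are those with $\gamma_\Sigma>0$. If $\Sigma'$ is a tree edge, then $g_{\Sigma'}$ is independent of $\mathcal D$. If $\Sigma$ is free, then the mean of $g_\Sigma\one_{\{\gamma_\Sigma>0\}}$ is at least $c\sqrt{n_\Sigma}/3$. Hence, for some $c_1>0$ and all large $n$,
\begin{equation}\label{eq-gain}
\E\sum_{\Sigma\in\mathcal D}g_\Sigma\geq c_1\sqrt q\,n^d.
\end{equation}

Let $D$ be the set of edges of the segments in $\mathcal D$, and $\chi=\one_{D\cap x^2}-\one_{D\cap x^1}$. Since $\mathcal D$ is even, at a marked contact either both passages contain exactly one edge of $D$, or neither does. We call the contact \emph{active} in the first case. The vertices of odd degree in $D$ are exactly those of the active contacts. The sum $\sum_{e\ni v}\chi_e$ is $\pm1$ at these vertices and $0$ at all others.

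\smallskip

\emph{The dual variables before and after the flow.} We denote by a prime the lengths and the dual variables of Proposition~\ref{prop-dual} evaluated at $X^{\ep\xi}$, and we write $\omega_v=\omega_v(\ep|\xi_v|)$. By Lemma~\ref{lem-taylor},
\begin{equation}\label{eq-lower}
\sum_e\chi_e(\ell'_e-\ell_e)\geq\ep\sum_{\Sigma\in\mathcal D}g_\Sigma-\sum_{vw\in D}(\omega_v+\omega_w)-2\ep\sum_v|\xi_v|,
\end{equation}
where the last sum runs over the vertices of the marked contacts in the box.

The slack of $x^i$ is zero for $X$. Now $x^i$ is also a stationary $2$-factor of $X^{\ep\xi}$, which has the law of $X$. By \eqref{eq-slack} its slack for $X^{\ep\xi}$ is $\I((\ell'-\ell)\one_{x^i})$. The first order terms in Lemma~\ref{lem-taylor} are centred, so
\begin{equation}\label{eq-budget}
\I\big(z's(x^i)\big)+\I(r'^+\one_{x^i})+\I\big(r'^-(1-\one_{x^i})\big)\leq C\ep^2,\qquad i=1,2.
\end{equation}
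An edge of $x^1\sd x^2$ belongs to one ground state and not to the other, so $r^+$ and $r^-$ vanish on it. Letting $\sigma_\alpha(\chi)=\sum_e\sigma_\alpha(e)\chi_e$, Proposition~\ref{prop-dual}~(i) gives
\begin{equation}\label{eq-diff}
\sum_e\chi_e(\ell'_e-\ell_e)=\sum_v(y'_v-y_v)\sum_{e\ni v}\chi_e+\sum_\alpha(z'_\alpha-z_\alpha)\,\sigma_\alpha(\chi)+\sum_e\chi_e(r_e'^+-r_e'^-).
\end{equation}

Call a blossom $\alpha=(S,T)$ \emph{tight} if $s_\alpha(x^1)=s_\alpha(x^2)=0$. In that case $(x^1\sd x^2)\cap\delta S$ has zero or two edges. If it has two, they contribute opposite signs to $s_\alpha(x^2)-s_\alpha(x^1)=0$. Hence $|\sigma_\alpha(\chi)|\leq1$, and $\sigma_\alpha(\chi)=0$ unless $|D\cap\delta S|$ is odd. This can only happen if $S$ separates the two vertices of an active contact.

If $\alpha$ is not tight, then $z_\alpha=0$ and
\begin{equation}\label{eq-nontight}
|(x^1\sd x^2)\cap\delta S|\leq s_\alpha(x^1)+s_\alpha(x^2)+2\leq2\big(s_\alpha(x^1)+s_\alpha(x^2)\big).
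\end{equation}
For $e=vw\in x^1\sd x^2$ we let
$$
B_e=r_e'^++r_e'^-+\omega_v+\omega_w+\sum_{\alpha\text{ not tight},\ e\in\delta S}z'_\alpha.
$$
By \eqref{eq-budget}, \eqref{eq-nontight} and mass transport, $\I(B)\leq C\ep^2$. For any two vertices $v,w$ we let
$$
\Delta_{vw}=|y'_v-y_v|+|y'_w-y_w|+\sum_{\alpha:\,vw\in\delta S}|z'_\alpha-z_\alpha|+2\ep(|\xi_v|+|\xi_w|).
$$
The expectation $\eta(\ep)$ of the sum of $\Delta_{vw}$ over all pairs in $[0,K)^d$ tends to $0$ with $\ep$. This is Lemma~\ref{lem-cont} for a function with values in $\ell^1$, which is integrable by Proposition~\ref{prop-dual}~(i).

\smallskip

\emph{Conclusion.} By \eqref{eq-lower} and \eqref{eq-diff},
$$
\ep\sum_{\Sigma\in\mathcal D}g_\Sigma\leq\sum_{e\in D}B_e+\sum_{vw}\Delta_{vw},
$$
where the last sum runs over the marked contacts in the box. Every edge of $D$ lies on a segment with an end in the box, so by mass transport the first sum on the right has mean at most $C\ep^2n^d$. The marks are independent of $X$ and $\xi$, so the second one has mean at most $q\,\eta(\ep)n^d$. By \eqref{eq-gain},
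$$
c_1\ep\sqrt q\leq C\ep^2+q\,\eta(\ep).
$$
We take $q=t\ep^2$ and let $\ep\to0$. This gives $c_1\sqrt t\leq C$ for every $t>0$, a contradiction.
\end{proof}

\begin{rem}
The argument does not exclude a single line, since there is then no contact. We do not claim that the ground state is unique. The next section shows that one line is harmless for the fluctuations.
\end{rem}

\section{Approximation by independent blocks}
\label{sec-blocks}

We come back to the functionals \eqref{eq-F12} and their optimizers $x^1,x^2$, in the regime \eqref{eq-regime}. Our aim is to show that $G=F^1-F^2$ has a small variance.

\subsection{Switching along the line}

Let $Q\subset[0,m]^d$ be a cube made of $L^d$ cells, and $N_Q$ its number of points. Let $E_Q$ be the following event: $Q$ lies in a block $B$, and the edges of $x^1\sd x^2$ with an end in $Q$ are contained in one alternating trail, possibly empty, with all its vertices in $B$.

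In any limit given by Lemma~\ref{lem-limit}, Theorem~\ref{thm-line} provides a finite trail containing these edges. The existence of such a trail in a given window depends on finitely many discrete variables. Hence, for fixed $L$,
\begin{equation}\label{eq-EQ}
m^{-d}\sum_Q\P(E_Q^c)\longrightarrow0,
\end{equation}
where the sum runs over all positions of $Q$.

\begin{lem}\label{lem-switch}
On $E_Q$, for every $h$ carried by the points of $Q$ and such that $|h_v|\leq1$,
$$
F^1(X^h)-F^1(X)\leq\sum_{v\in Q}\Big(\langle h_v,u_v(x^2)\rangle+4\,\omega_v(|h_v|)\Big)+CL.
$$
\end{lem}

\begin{proof}
If $N_Q\leq2$ this follows from Lemma~\ref{lem-elem}~(ii), and if the trail does not meet $Q$ it follows from Lemma~\ref{lem-taylor} applied to $x^1$. Otherwise let $\Gamma$ be the part of the trail between its first visit $a$ and its last visit $b$ to $Q$. The graph $x^1\sd\Gamma$ has the same edges as $x^2$ at each vertex of $Q$ other than $a$ and $b$.

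Let $H$ consist of the edge $ab$, if $a\neq b$, and of double edges from $a$ to two other points of $Q$. Its length is at most $5\sqrt d\,L$, both in $X$ and in $X^h$. The simple graphs $x^i\sd\Gamma$ have degree two away from $a$ and $b$. After adding $H$, they satisfy the assumption of Lemma~\ref{lem-elem}~(i), in the cube for $i=1$ and in the block $B$ for $i=2$. The optimality of $x^2$ in $B$ gives
$$
\ell(x^1\sd\Gamma)-\ell(x^1)=\ell(x^2)-\ell(x^2\sd\Gamma)\leq5\sqrt d\,L.
$$
We now bound $F^1(X^h)$ by the length in $X^h$ of $x^1\sd\Gamma$ together with $H$, and apply Lemma~\ref{lem-taylor} to $x^1\sd\Gamma$, whose degrees are at most four. The first order terms at $a$ and $b$ are absorbed in $CL$.
\end{proof}

So, up to an error $CL$, the gradient of $F^2$ is a supergradient of $F^1$. We deduce that the two gradients agree after smoothing, and then that $G$ essentially depends only on the numbers of points $N=(N_k)$.

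\begin{prop}\label{prop-cond}
Under \eqref{eq-regime}, $\E\Var(G\,|\,N)=o(m^d)$.
\end{prop}

\begin{proof}
Given $N$, we view $F^i$ as a function of the positions $U=(U_v)$ in the cells of $[0,m]^d$. Let $f^i$ be its composition with $\Pi$ in each variable. We fix $\ep\in(0,1)$ and let
$$
g=\E_\xi\big[\nabla(f^1-f^2)(U+\ep\xi)\big],
$$
where $\E_\xi$ integrates over $\xi$ only. Then $|g_v|\leq4$. Given $Q$ and $0<\theta\leq1/4$, we let $h_v=\theta g_v$ for $v$ in $Q$ and $h_v=0$ otherwise. Note that $h$ does not depend on $\xi$. We estimate in two ways the increment of
$$
\psi(t)=\E_\xi f^1(U+th+\ep\xi).
$$

First, Gaussian integration by parts gives
$$
\psi''(t)=\ep^{-1}\,\E_\xi\big[\langle h,\nabla f^1(U+th+\ep\xi)\rangle\,\langle h,\xi\rangle\big],
$$
so $|\psi''|\leq32\,\theta^2N_Q^{3/2}/\ep$. Hence
\begin{equation}\label{eq-psi1}
\psi(1)-\psi(0)\geq\big\langle h,\E_\xi\nabla f^1(U+\ep\xi)\big\rangle-16\,\theta^2N_Q^{3/2}/\ep.
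\end{equation}

Next, let $W=U+\ep\xi$. We have $\Pi(W_v+h_v)=\Pi(\Pi(W_v)+O_vh_v)$, where $O_v$ is the differential of $\Pi$ at $W_v$, a diagonal matrix of signs. Moreover $\nabla_vf^2(W)=O_v\nabla_vF^2(X^{\ep\xi})$. So Lemma~\ref{lem-switch}, applied to the configuration $X^{\ep\xi}$, gives
\begin{equation}\label{eq-psi2}
f^1(W+h)-f^1(W)\leq\langle h,\nabla f^2(W)\rangle+4\sum_{v\in Q}\omega_v(4\theta)+CL+16\,\theta N_Q\one_{E_Q^c}.
\end{equation}
Here $\omega_v$ and $E_Q$ refer to $X^{\ep\xi}$, and outside $E_Q$ we have used Lemma~\ref{lem-elem}~(ii).

We take expectations in \eqref{eq-psi1} and \eqref{eq-psi2}. Since $X^{\ep\xi}$ has the law of $X$,
$$
\theta\,\E\sum_{v\in Q}|g_v|^2\leq C\big(L+\theta^2L^{3d/2}/\ep\big)+C\theta L^d\,\P(E_Q^c)^{1/2}.
$$
We sum over $Q$. Each cell at distance at least $L$ from the boundary is counted $L^d$ times, so by \eqref{eq-EQ}
$$
\limsup\,m^{-d}\,\E|g|^2\leq C\Big(\frac{L^{1-d}}\theta+\frac{\theta L^{d/2}}\ep\Big).
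$$
For $\theta=L^{1/2-3d/4}$ the right-hand side is at most $CL^{(2-d)/4}/\ep$. As $d\geq3$, letting $L\to\infty$ gives $\E|g|^2=o(m^d)$.

\smallskip

We conclude by splitting the spectrum, as in \cite{ChaSuper}. Given $N$, expand $G$ on orthonormal Neumann eigenfunctions of the product of the cells, with eigenvalues $\mu_j$ and coefficients $c_j$. The nonzero eigenvalues are larger than $1$. Since $g$ is the gradient of $e^{\ep^2\Delta/2}G$,
$$
\sum_j\mu_jc_j^2=\E\big[|\nabla G|^2\,\big|\,N\big],\qquad\sum_j\mu_je^{-\ep^2\mu_j}c_j^2=\E\big[|g|^2\,\big|\,N\big].
$$
We use the first identity for $\mu_j>\ep^{-2}$ and the second one for $0<\mu_j\leq\ep^{-2}$. This gives
$$
\E\Var(G\,|\,N)\leq16\,\ep^2\lambda m^d+3\,\E|g|^2,
$$
and $\ep$ is arbitrary.
\end{proof}

\subsection{Fluctuations of the numbers of points}

The heat flow does not change the numbers $N_k$. We handle them with Lemma~\ref{lem-elem}~(iii), which says that a point can be added for free where three points coincide.

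\begin{prop}\label{prop-var}
Under \eqref{eq-regime}, $\limsup\,m^{-d}\Var G\leq C(d)\,e^{-\lambda_0/2}$.
\end{prop}

\begin{proof}
We number the cells of $[0,m]^d$. Let $Y_i$ be the configuration in the $i$-th cell, $N_i$ its cardinality, and $p_i$ the centre of this cell. Let $\mathcal F_i$ be generated by $Y_1,\dots,Y_i$. For a configuration $Y$ in the $i$-th cell, let $\phi_i(Y)$ be the integral of $G$ over the cells of larger index, when $Y_i$ is replaced by $Y$. This function is $\mathcal F_{i-1}$-measurable and $4$-Lipschitz in each point, and $\phi_i(k\delta_{p_i})$ does not depend on $k\geq3$. The martingale decomposition of $G$ gives
$$
\Var G\leq\sum_i\E D_i^2,\qquad D_i=\phi_i(Y_i)-\phi_i(3\delta_{p_i}).
$$
We fix an integer $k\geq3$ and $\eta>0$, and distinguish three cases.

If $N_i\leq2$, we move the points of $Y_i$ to $p_i$ and add at most three points. By Lemma~\ref{lem-elem}~(iv), the cost is controlled by the distance $\rho$ from $p_i$ to the points of the other cells, in the cube and in the block. These two variables are independent of $Y_i$, and their second moments are bounded in terms of $d$ only. So
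$$
\E[D_i^2\one_{\{N_i\leq2\}}]\leq C(d)\,\P(N_i\leq2)\leq C(d)\,e^{-\lambda/2}.
$$

If $N_i>k$, then $|D_i|\leq4\sqrt d\,N_i$. The contribution of this case tends to $0$ as $k\to\infty$, uniformly in $i$ and along the sequence.

If $N_i=j$ with $3\leq j\leq k$, then $|D_i|$ is at most the oscillation of $\phi_i$ over the configurations of $j$ points. By the Arzel\`a--Ascoli theorem, the square of the oscillation of such a Lipschitz function is at most $\eta$ plus $C(\eta,k)$ times its variance. Hence
$$
\E[D_i^2\one_{\{3\leq N_i\leq k\}}]\leq\eta+C(\eta,k)\,\E\zeta_i^2,\qquad\zeta_i=\E[G\,|\,\mathcal F_i]-\E[G\,|\,\mathcal F_{i-1},N_i].
$$
The $\zeta_i$ are orthogonal to each other and to all functions of $N$, and $\E[G\zeta_i]=\E\zeta_i^2$. By Bessel's inequality and Proposition~\ref{prop-cond},
$$
\sum_i\E\zeta_i^2\leq\E\Var(G\,|\,N)=o(m^d).
$$
We finally let $\eta\to0$ and $k\to\infty$.
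\end{proof}

\section{The central limit theorem}
\label{sec-clt}

\subsection{Poisson samples}

Let $\mathcal P_t$ be a Poisson process with intensity $t$ on $[0,1]^d$. We let $\Phi(t)=\E F(\mathcal P_t)$ and
$$
Z_t=t^{1/d-1/2}\big(F(\mathcal P_t)-\Phi(t)\big),\qquad W_t=t^{-1/2}\big(|\mathcal P_t|-t\big).
$$

\begin{prop}\label{prop-poisson}
As $t\to\infty$, the pair $(Z_t,W_t)$ converges in law, with its second moments, to a centred Gaussian vector $(Z,W)$. Moreover $\sigma^2=\Var Z$ and $\kappa=\Cov(Z,W)$ satisfy $\sigma^2>\kappa^2$.
\end{prop}

\begin{proof}
Given $\lambda_0\geq1$, we let $m=\lfloor(t/\lambda_0)^{1/d}\rfloor$ and $\lambda=t/m^d$, so that $\lambda\to\lambda_0$. After a dilation by $m$,
$$
Z_t=\lambda^{1/d-1/2}m^{-d/2}(F^1-\E F^1).
$$
Let $\tilde Z_t$ be the same expression with $F^2$ in place of $F^1$. Let $\eta>0$. By Proposition~\ref{prop-var} and a diagonal argument, we can choose $\lambda_0$ and then a fixed $M$ such that
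$$
\limsup_{t\to\infty}\|Z_t-\tilde Z_t\|_2\leq\eta.
$$
Up to the points outside the blocks, which are negligible in $W_t$, the pair $(\tilde Z_t,W_t)$ is a normalized sum of independent and identically distributed vectors, one for each block. Their moments are finite by Lemma~\ref{lem-elem}~(v), and continuous in $\lambda$. By Lyapunov's theorem this pair converges to a Gaussian vector, with its second moments. As $\eta$ is arbitrary, the covariance matrix of $(Z_t,W_t)$ satisfies the Cauchy criterion, and the first assertion follows.

\smallskip

Let us check that $\kappa>0$. We have $t\,\Phi'(t)=\Cov(F(\mathcal P_t),|\mathcal P_t|)$, so $\Phi'(t)=(\kappa+o(1))\,t^{-1/d}$. On the other hand, as soon as there are three points, $F$ is at least the sum of the nearest neighbour distances. So $\Phi(t)\geq c\,t^{1-1/d}$ for large $t$, and $\kappa>0$.

\smallskip

Now $\sigma^2-\kappa^2$ is the limit of $\Var(Z_t-\kappa W_t)$. This variance is $t^{-1}\Var\Psi(Y)$, where $Y$ is a Poisson process with intensity one on a cube of volume $t$ and $\Psi(Y)=F(Y)-\kappa|Y|$. In this cube we take of the order of $t$ disjoint cubes $Q_i$ of diameter $\kappa/4$. Let $v_0$ be their volume, $n_i$ their numbers of points, and
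$$
H=\sum_i\big(n_i\one_{\{n_i\geq4\}}-v_0\one_{\{n_i\geq3\}}\big).
$$
The terms are independent and centred, so $\Var H\leq Ct$. By Mecke's formula \cite[Chapter 4]{LaP},
$$
\E[H\,\Psi(Y)]=\sum_i\E\Big[\one_{\{n_i\geq3\}}\int_{Q_i}\big(\Psi(Y+\delta_p)-\Psi(Y)\big)\,dp\Big].
$$
By Lemma~\ref{lem-elem}~(iv), the integrand is at most $-\kappa/2$ when $n_i\geq3$. So $\E[H\Psi(Y)]\leq-ct$ for some $c>0$. The Cauchy--Schwarz inequality gives $\Var\Psi(Y)\geq c^2t/C$, whence $\sigma^2>\kappa^2$.
\end{proof}

\subsection{A fixed number of points}

\begin{thm}\label{thm-main}
Let $d\geq3$, and let $F_n$ be the length of the shortest $2$-factor of $n$ independent uniform points of $[0,1]^d$. Then, with $\tau^2=\sigma^2-\kappa^2\in(0,\infty)$,
$$
n^{2/d-1}\Var F_n\longrightarrow\tau^2\qquad\text{and}\qquad n^{1/d-1/2}(F_n-\E F_n)\Longrightarrow\mathcal N(0,\tau^2).
$$
\end{thm}

\begin{proof}
We build all the $F_n$ from one sequence of points. Lemma~\ref{lem-elem}~(iv) gives
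\begin{equation}\label{eq-addone}
\|F_{n+1}-F_n\|_4\leq Cn^{-1/d}.
\end{equation}
We realize $F(\mathcal P_n)$ as $F_\nu$, where $\nu$ is an independent Poisson variable with mean $n$, and we let $Y_n=n^{1/d-1/2}(F_n-\Phi(n))$. Let $\varphi$ be bounded and $1$-Lipschitz, and $0<\delta<1$. By \eqref{eq-addone}, for large $n$,
$$
\Big|\E\varphi(Y_n)-\E\big[\varphi(Z_n)\,\big|\,|W_n|\leq\delta\big]\Big|\leq C\delta.
$$
By Proposition~\ref{prop-poisson}, the conditional expectation converges to $\E[\varphi(Z)\,|\,|W|\leq\delta]$. Letting $\delta\to0$, we find that $Y_n$ converges in law to $\mathcal N(0,\tau^2)$.

By \eqref{eq-addone} again, resampling one of the $n$ points changes $F_n$ by at most $Cn^{-1/d}$ in $L^4$. The increments of the Doob martingale of $F_n$ obey the same bound, so $Y_n-\E Y_n$ is bounded in $L^4$ by Burkholder's inequality. Since $Y_n$ is tight, $\E Y_n$ is bounded, and so is $\|Y_n\|_4$. Therefore $\E Y_n\to0$ and $\Var Y_n\to\tau^2$, which concludes the proof.
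\end{proof}

\begin{rem}
The assumption $d\geq3$ is used only in Proposition~\ref{prop-cond}, where the switching cost $L$ has to be negligible compared with $L^{d/2}$. In the plane the present proof would require a switching cost $o(L)$.
\end{rem}

{\footnotesize
\begin{thebibliography}{99}

\bibitem{AW} M.~Aizenman and J.~Wehr. Rounding effects of quenched randomness on first-order phase transitions. \emph{Comm. Math. Phys.} 130, 1990.

\bibitem{Alex} K.~S. Alexander. The RSW theorem for continuum percolation and the CLT for Euclidean minimal spanning trees. \emph{Ann. Appl. Probab.} 6, 1996.

\bibitem{AB} F.~Avram and D.~Bertsimas. On central limit theorems in geometrical probability. \emph{Ann. Appl. Probab.} 3, 1993.

\bibitem{BHH} J.~Beardwood, J.~H. Halton and J.~M. Hammersley. The shortest path through many points. \emph{Proc. Cambridge Philos. Soc.} 55, 1959.

\bibitem{Cao} S.~Cao. Central limit theorems for combinatorial optimization problems on sparse Erd\H{o}s--R\'enyi graphs. \emph{Ann. Appl. Probab.} 31, 2021.

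\bibitem{ChaICM} S.~Chatterjee. A short survey of Stein's method. In \emph{Proceedings of the International Congress of Mathematicians}, Seoul, 2014.

\bibitem{ChaSuper} S.~Chatterjee. \emph{Superconcentration and related topics}. Springer, 2014.

\bibitem{CS} S.~Chatterjee and S.~Sen. Minimal spanning trees and Stein's method. \emph{Ann. Appl. Probab.} 27, 2017.

\bibitem{Edm} J.~Edmonds. Maximum matching and a polyhedron with $0,1$-vertices. \emph{J. Res. Nat. Bur. Standards} 69B, 1965.

\bibitem{EJ} J.~Edmonds and E.~L. Johnson. Matching, Euler tours and the Chinese postman. \emph{Math. Programming} 5, 1973.

\bibitem{FP} A.~Frieze and W.~Pegden. Separating subadditive Euclidean functionals. \emph{Random Structures Algorithms} 51, 2017.

\bibitem{HJW} A.~E. Holroyd, S.~Janson and J.~W\"astlund. Minimal matchings of point processes. \emph{Probab. Theory Related Fields} 184, 2022.

\bibitem{KL} H.~Kesten and S.~Lee. The central limit theorem for weighted minimal spanning trees on random points. \emph{Ann. Appl. Probab.} 6, 1996.

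\bibitem{KR} K.~Krishnan and G.~Ray. Uniqueness and CLT for the ground state of the disordered monomer-dimer model on $\Z^d$. Preprint, 2024.

\bibitem{LaP} G.~Last and M.~Penrose. \emph{Lectures on the Poisson process}. Cambridge Univ. Press, 2018.

\bibitem{LyP} R.~Lyons and Y.~Peres. \emph{Probability on trees and networks}. Cambridge Univ. Press, 2016.

\bibitem{Mor} G.~Mordant. A central limit theorem for the random assignment problem. arXiv:2608.05123, 2026.

\bibitem{NS} C.~M. Newman and D.~L. Stein. Are there incongruent ground states in 2D Edwards--Anderson spin glasses? \emph{Comm. Math. Phys.} 224, 2001.

\bibitem{PY} M.~D. Penrose and J.~E. Yukich. Central limit theorems for some graphs in computational geometry. \emph{Ann. Appl. Probab.} 11, 2001.

\bibitem{Sch} A.~Schrijver. \emph{Combinatorial optimization: polyhedra and efficiency}. Springer, 2003.

\bibitem{Steele} J.~M. Steele. \emph{Probability theory and combinatorial optimization}. SIAM, 1997.

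\bibitem{Yukich} J.~E. Yukich. \emph{Probability theory of classical Euclidean optimization problems}. Lecture Notes in Math. 1675, Springer, 1998.

\end{thebibliography}
}

\end{document}
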